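\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bump}{\mathfrak{b}}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Uniqueness of stationary Hamilton--Jacobi evolutions]{Uniqueness of stationary randomly kicked Hamilton--Jacobi evolutions on $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a uniformly convex Hamilton--Jacobi equation on $\R^d$, kicked by a smooth shot noise whose amplitudes have a log-convex power tail of arbitrarily high order, has exactly one spacetime-stationary solution of each slope. The dimension, the viscosity $\nu\ge0$, and the strength of the noise are arbitrary. The solution is a function of the past forcing, attracts other solutions on average, and converges in the inviscid limit. The proof needs neither a Cole--Hopf transform nor curvature of the shape function. It combines the Ehrhard and BK inequalities to make two solutions pass through a common kick.
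\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the randomly kicked Hamilton--Jacobi equation
\begin{equation}\label{eq:HJ}
\partial_th=\nu\Delta h+H(\nabla h)+\sum_{j\in\Z}V_j(x)\,\delta(t-j)
\end{equation}
on $\R\times\R^d$. Here $d\ge1$, $\nu\ge0$, and $H$ is smooth with $\kappa^{-1}\le D^2H\le\kappa$ for some $\kappa<\infty$. If $H(p)=|p|^2/2$, then \eqref{eq:HJ} is a KPZ equation and $u=-\nabla h$ solves a stochastic Burgers equation. The kicks are the shot noises
\[
V_j(x)=\sum_{(j,y,a)\in\omega}a\,\rho(x-y).
\]
The profile $\rho\ge0$ is smooth and supported in the unit ball, on which it satisfies $\rho(0)=1$ and $\rho(x)\le1-c|x|^2$. The set $\omega$ is a Poisson process on $\Z\times\R^d\times(0,\infty)$ with intensity $-\Lambda'(a)\,\dif y\,\dif a$ at each time, where $\Lambda\in\mathcal C^1([0,\infty))$ satisfies
\begin{equation}\label{eq:tail}
\Lambda\text{ is log-convex},\qquad\Lambda(\infty)=0,\qquad c\le-(1+a)^{\alpha+1}\Lambda'(a)\le C.
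\end{equation}
Examples are $(1+a)^{-\alpha}$, $\e^{-a}+\eps(1+a)^{-\alpha}$, and their multiples and dilates. We call $(j,y,a)\in\omega$ a \emph{bump}, with time $j$, center $y$, and amplitude $a$.

Write $h_j=h(j,\cdot)$ for the solution just before the $j$th kick. A \emph{stationary solution with slope $b\in\R^d$} is a random solution $h$, defined for all times and normalized by $h(0,0)=0$, with three properties. First, $h_j(x)=b\cdot x+o(|x|)$ almost surely. Second, the law of $(\nabla h,\omega)$ is invariant under translations of $\Z\times\R^d$. Third, $h$ is \emph{nonanticipating}: the bumps at times $j\ge0$ are independent of the $\sigma$-algebra generated by $(h_j)_{j\le0}$ and the earlier bumps. Our result is as follows.

\begin{thm}\label{thm:main}
There is an $\alpha_0=\alpha_0(d)$ so that if $\alpha\ge\alpha_0$, then the following hold for every $\nu\ge0$ and $b\in\R^d$.
\begin{enumerate}
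\item There is a stationary solution $h^{\nu,b}$ with slope $b$ for which $h_0^{\nu,b}$ is a function of the bumps at negative times. Every stationary solution with slope $b$ equals $h^{\nu,b}$ almost surely.
\item Let $h$ solve \eqref{eq:HJ} from a deterministic continuous $h_0(x)=b\cdot x+o(|x|)$. Let $D\subset(0,\infty)\times\R^d$ be a convex body, and let $(t_n,x_n)$ be uniform on $nD\cap(\Z\times\R^d)$ and independent of $\omega$. Then for each $r<\infty$, the oscillation of $h_{t_n}-h^{\nu,b}_{t_n}$ on the ball $B(x_n,r)$ tends to $0$ in probability.
\item The map $(\nu,b)\mapsto h^{\nu,b}$ is continuous in probability on $[0,\infty)\times\R^d$, for the topology of locally uniform convergence. In particular, $h^{\nu,b}\to h^{0,b}$ as $\nu\downarrow0$.
\end{enumerate}
\end{thm}

Part (1) is a \emph{one force--one solution principle}. Bakhtin and Khanin \cite[Conjecture 1]{BK} conjectured this principle, together with the continuity in $\nu$, for convex Hamiltonians and rapidly decorrelating forcing, in every dimension and at every viscosity and slope. Theorem~\ref{thm:main} confirms their prediction for \eqref{eq:HJ} in the class of spacetime-stationary solutions.

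On the torus these questions are well understood \cite{EKMS,IK,GIKP}. On the line, uniqueness was proved for the Burgers equation in \cite{BCK,Bak,BL,DGR,Li}, and nonquadratic Hamiltonians were treated in \cite{DDGLR}. Those proofs depend on the ordering of $\R$. For $d\ge3$, quadratic $H$, and weak noise, one can work perturbatively with the stochastic heat equation; see \cite{Kif} and, on the lattice, \cite{HKN}. For noise of arbitrary strength, Dunlap \cite{Dun} constructed stationary solutions of the Burgers equation with Gaussian forcing when $d<4$, and left uniqueness and convergence open. That paper is our starting point. We know of no published uniqueness theorem on $\R^d$, $d\ge2$, beyond weak noise.

A nonquadratic Hamiltonian brings two further obstacles. When $\nu>0$ there is no Cole--Hopf transform, so the solution is not given by a Gibbs measure on paths. There is also no Galilean symmetry, so the shape function is unknown. Its strict convexity, on which the usual approach through one-sided minimizers rests, is listed as open in \cite[Section 4]{BK}. Our argument allows the shape function to have flat pieces.

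The theorem does not settle the conjecture in full. We use the power tail in \eqref{eq:tail} in an essential way, although its order may be as high as we like. So the Gaussian forcing of \cite{Dun} is not covered. We do not treat solutions that are stationary only in time, and part (2) is weaker than almost sure pullback attraction.

\subsection*{Plan of the proof and of the paper}

In Section~\ref{sec:wp} we define a superadditive point-to-point kernel $G$, in the spirit of the metric problem of homogenization theory \cite{JST}. Cutting a solution at a single time turns it into a maximization problem for $G$, with a logarithmic error. Section~\ref{sec:moments} identifies the growth rate and bounds the nonrandom fluctuation of $G$ between two powers. We use an Alexander-type bisection \cite{Ale} and the approximate shear argument of Bakhtin and Dow \cite{BD}.

The main step is in Section~\ref{sec:tail}. Along a sequence of scales, the centered kernel exceeds any given multiple of its mean negative part with probability bounded below. Otherwise, Ehrhard's inequality would make the kernel asymptotically deterministic, and a geometric argument shows that this contradicts the two power bounds.

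On such an upper-tail event, every stationary solution grows unusually fast. By the BK inequality, it is unlikely to do so using different bumps from those used by the kernel. Section~\ref{sec:merge} shows that two solutions which use a common bump in the distant past have nearly equal increments at present. These facts give uniqueness in Section~\ref{sec:unique}. A tightness argument in Section~\ref{sec:tight} then completes the proof of Theorem~\ref{thm:main}.

\subsection*{Notation}

We put $\langle x\rangle=1+|x|$ and $x^\pm=\max\{\pm x,0\}$, and write $\osc(f;A)$ for the diameter of $f(A)$. We call $f$ \emph{semiconvex} if $f+\frac\kappa2|\cdot|^2$ is convex. Constants $c,C\in(0,\infty)$ may change from line to line. In Sections~\ref{sec:wp} and~\ref{sec:moments} they are uniform for bounded $\nu$ and $b$.

A shear of spacetime preserves the law of $\omega$. After a shear and the subtraction of a multiple of $t$, we may thus assume $H(0)=0$ and $DH(0)=0$. The Legendre transform $L$ of $H$ then has $L(0)=0$, $DL(0)=0$, and $\kappa^{-1}\le D^2L\le\kappa$.

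\section{Well-posedness and the kernel}\label{sec:wp}

We solve \eqref{eq:HJ} for continuous data $f$ with $f^+=o(|x|^2)$ and $f^-=O(|x|^2)$. Let $\mathsf W$ be an auxiliary Brownian motion, with expectation $\mathsf E$. For an adapted square-integrable control $v$, put $X_t=x+\int_0^tv+\sqrt{2\nu}\,\mathsf W_t$. The solution map $S_{m,n}:h_m\mapsto h_n$ is
\begin{equation}\label{eq:control}
S_{m,n}f(x)=\sup_v\mathsf E\Big[f(X_{n-m})+\sum_{k=1}^{n-m}V_{n-k}(X_k)-\int_0^{n-m}L(v_t)\,\dif t\Big].
\end{equation}
Thus $h_{j+1}=\Phi(h_j+V_j)$, where $\Phi$ is the unforced time-one map. The function $\Phi f$ depends continuously on $(\nu,f)$ under locally uniform convergence with uniform growth bounds. For these standard facts see \cite{FS,DLL}.

By \eqref{eq:control}, $S_{m,n}f$ is nondecreasing and convex in $(f,V)$, and $S_{m,n}$ commutes with adding constants. Using the controls $v\mp w$ from the points $x\pm w$ shows that $\Phi f$ is always semiconvex.

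Fix $\beta>0$ with $2\kappa\nu\beta\le1$. In place of the linearity provided by the Cole--Hopf transform, we have
\begin{equation}\label{eq:softmax}
\exp\big(\beta S_{m,n}\max_{i\le k}f_i\big)\le\sum_{i\le k}\exp(\beta S_{m,n}f_i).
\end{equation}
To see this, let $h^i$ be smooth unforced solutions, $\bar h=\beta^{-1}\log\sum\e^{\beta h^i}$, and $\pi_i=\e^{\beta(h^i-\bar h)}$. Then
\[
\partial_t\bar h-\nu\Delta\bar h-H(\nabla\bar h)=\sum\pi_iH(\nabla h^i)-H(\nabla\bar h)-\nu\beta\sum\pi_i|\nabla h^i-\nabla\bar h|^2\ge0.
\]
A kick adds the same function to each $h^i$ and to $\bar h$. The comparison principle gives \eqref{eq:softmax} for $\nu>0$ and bounded smooth data and kicks, and the general case follows by approximation.

For $w=(m,y)$ and $z=(n,x)$ with $m<n$, define
\[
\ell_y(x)=-L(y-x),\qquad\Gamma(w,z)=S_{m+1,n}\ell_y(x),\qquad G(w,z)=\hat V_m(y)+\Gamma(w,z),
\]
where
\[
\hat V_m(y)=\sup_{0<\eps\le1/2}\big\{\mathsf EV_m(y+\sqrt{2\nu\eps}\,\mathsf W_1)-2\kappa\nu d\log(1/\eps)\big\}.
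\]
The kernel $G(w,z)$ depends only on the kicks at times in $[m,n)$, and is convex and nondecreasing in them. The function $\Gamma$ is semiconvex in $x$, and also in $y$ because $S_{m+1,n}$ is convex and monotone.

Let $M_j(y)$ be the total amplitude of the bumps of time $j$ centered in $B(y,1)$. The choices $\eps=1/2$ and $\eps=(2+M_j)^{-2}$ give, with $C_1=2\kappa\nu d\log2$,
\begin{equation}\label{eq:Vhat}
\hat V_j\ge-C_1,\qquad\hat V_j\ge V_j-C\log(2+M_j).
\end{equation}

\begin{lem}\label{lem:lower}
If $h$ is a solution and $h_m$ is semiconvex, then $h(z)\ge h(w)+G(w,z)$. In particular, $G(w,z)\ge G(w,w')+G(w',z)$ for every $w'$ at an intermediate time.
\end{lem}

\begin{proof}
By monotonicity we may take $n=m+1$. Put $T=1/(1-\eps)$ and use the control $v_t=y-x-Y_t/(T-t)$, where $Y_t=X_t-x-t(y-x)$. Then $Y$ is a Brownian bridge on $[0,T]$, and $X_1$ is Gaussian with mean $y$ and variance $2\nu\eps$ in each coordinate. Hence
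\[
\mathsf E\int_0^1L(v_t)\,\dif t\le L(y-x)+\kappa\nu d\log(1/\eps),\qquad\mathsf Eh_m(X_1)\ge h_m(y)-\kappa\nu d\eps.
\]
Optimizing over $\eps$ proves the first claim. The second is the case $h=G(w,\cdot)$.
\end{proof}

Iterating the lemma along a straight line gives the cone inequality
\begin{equation}\label{eq:cone}
h(w+(l,y))\ge h(w)-lL(-y/l)-C_1l,\qquad l\ge1.
\end{equation}

The reverse of Lemma~\ref{lem:lower} requires some control at infinity. We call a problem \emph{$R$-tame} if its time interval has length at most $R$, its terminal point $z=(n,x)$ has $|x|\le R$, its kicks satisfy $M_j(y)\le R\langle y\rangle$, and its data lie between $-R\langle y\rangle^2$ and $R\langle y\rangle$. We always take $R$ large. Comparison with the zero control in \eqref{eq:control} shows that nearly optimal controls then have $\mathsf E\int|v|^2\le R^C$, that all slices of the solution are $R^C$-tame data, and that
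\begin{equation}\label{eq:crude}
-R^C\langle y\rangle^2\le\Gamma((j,y),z)\le R^C\min\{\langle x\rangle,\langle y\rangle\}-c|x-y|^2/(n-j).
\end{equation}
The exponents here are absolute, and the upper bound does not need $|x|\le R$.

Let $\Psi F=S_{m+1,n}\Phi F(x)$ be the value at $z$ produced by the profile $F$ just after kick $m$.

\begin{lem}\label{lem:upper}
In an $R$-tame problem with data $F$, we have
\begin{equation}\label{eq:upper}
\Psi F\le\max_y\,[F(y)+\Gamma((m,y),z)]+C\log R.
\end{equation}
If $F'$ is also $R$-tame, and $F\le F'$ wherever $F+\Gamma((m,\cdot),z)\ge\Psi F-\log^{3/2}R$, then $\Psi F\le\Psi F'+R^{-2}$.
\end{lem}

\begin{proof}
We begin with one time step, where the estimate is close to known vanishing viscosity rates \cite{CD}. Let $v$ have cost $J=\mathsf E\int_0^1L(v_t)\,\dif t$, and put $\tau=1/(2+J)$. The function $\psi(t,\xi)=(t+\tau)L(\xi/(t+\tau))$ satisfies $\partial_t\psi+v\cdot\nabla\psi\le L(v)$ and $\Delta\psi\le\kappa d/(t+\tau)$. Also $L(\xi)\le\psi(1,\xi)+C\tau|\xi|^2$. It\^o's formula therefore gives
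\[
\mathsf EL(X_1-X_0)\le J+C\log(2+J).
\]

Let $R'$ be a large fixed power of $R$. On $B(0,R')$ we deduce that $\Phi F\le\max_y[F(y)+\ell_y]+C\log R$, with the maximum attained in $B(0,R^C)$. Cover the latter ball by polynomially many cubes so small that, on $B(0,R')$, the function $\ell_y$ changes by at most $1$ as $y$ ranges over a cube. Let $y_i$ maximize $F$ on the $i$th cube. Then, on all of $\R^d$,
\[
\Phi F\le\max\Big\{\max_i\,[F(y_i)+\ell_{y_i}]+C\log R,\ \chi\Big\},\qquad\chi=CR^2+2R\langle\cdot\rangle-RR',
\]
because $\Phi F\le CR^2+R\langle\cdot\rangle\le\chi$ outside $B(0,R')$. If $R'$ is a high enough power of $R$, then $S_{m+1,n}\chi(x)\le F(0)+\Gamma((m,0),z)$. Now \eqref{eq:softmax} gives \eqref{eq:upper}.

For the second claim, put $F''=\min\{F,\Psi F-\log^{3/2}R-\Gamma((m,\cdot),z)\}$, so that $F\le\max\{F',F''\}$. By \eqref{eq:upper}, $\Psi F''\le\Psi F-\frac12\log^{3/2}R$. Another use of \eqref{eq:softmax} finishes the proof.
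\end{proof}

For a solution $h$ with semiconvex slices and a terminal point $z$, define
\[
U_j(y)=C_1+h(z)-h_j(y)-\Gamma((j,y),z),\qquad s_j=U_j-V_j.
\]
We call $s_j(y)$ the \emph{slack}. It measures the loss from being forced through $(j,y)$. In an $R$-tame problem, the preceding lemmas, \eqref{eq:Vhat}, and \eqref{eq:crude} give
\begin{equation}\label{eq:slack}
|\min s_j|\le C\log R,\qquad s_j(y)\ge R^{-C}|y|^2-R^C.
\end{equation}
Moreover, $0\le U_j(y+y')\le U_j(y)+p\cdot y'+\kappa|y'|^2$ for any supergradient $p$ at $y$. This forces $|p|^2\le4\kappa U_j(y)$, so
\begin{equation}\label{eq:sqrt}
\sqrt{U_j}\ \text{is $\sqrt\kappa$-Lipschitz.}
\end{equation}

\section{Pointwise moment bounds}\label{sec:moments}

Let $f_b(x)=b\cdot x$. This section establishes the following description of the growth rate.

\begin{prop}\label{prop:rate}
There is a strictly convex function $\lambda(b)$, jointly continuous in $(\nu,b)$, so that the centered kernel $g(w,z)=G(w,z)-(\lambda(b),b)\cdot(z-w)$ satisfies
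\begin{gather}
\inf_x\E|g(0,(n,x))|+\E|S_{0,n}f_b(0)-\lambda(b)n|\le Cn^{3/4},\label{eq:rateupper}\\
-\E g(0,z)\ge(c|z|^c-C)^+.\label{eq:ratelower}
\end{gather}
\end{prop}

We first record a concentration estimate. For $\theta\in(0,1]$, put
\[
\Xi=1+\sup\{M_j(y)\langle y\rangle^{-\theta}:0\le j\le2n,\ y\in\R^d\}.
\]
Summing over unit cubes shows that
\begin{equation}\label{eq:Xi}
\E\,\Xi^q\le Cn\qquad\text{if }d/\theta<q<\alpha.
\end{equation}

\begin{lem}\label{lem:conc}
Fix $k$ and $p\ge2$, and let $\alpha$ be large in terms of $d,k,p$. If $Z$ is $S_{0,n}f_b(0)$, or is $G(w,z)$ or $\Gamma(w,z)$ with $w,z\in[0,2n]\times B(0,n^k)$, then $\|Z-\E Z\|_{L^p}\le Cn^{2/3}$.
\end{lem}

\begin{proof}
Resample one kick, and let $\bar\Xi$ be the sum of the old and new values of $\Xi$. Nearly optimal controls have $\mathsf E|X_t|\le C(n\bar\Xi)^{k'}$, with $k'$ depending only on $k$. By \eqref{eq:control}, $Z$ changes by at most $C\bar\Xi(n\bar\Xi)^{k'\theta}$. If $\theta$ is small and $q$ is large, then \eqref{eq:Xi} bounds this by $Cn^{1/6}$ in $L^p$. Apply Burkholder's inequality to the martingale that reveals one kick at a time.
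\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rate}]
The sequence $\mu_n=\sup_x[\E G(0,(n,x))-b\cdot x]$ is superadditive. By \eqref{eq:crude} and \eqref{eq:Xi} it is finite, and for large $n$ only $|x|\le n^{k_1}$ contribute to $\mu_{2n}$, where $k_1$ is absolute. Fix such an $x$. With probability tending to $1$, \eqref{eq:upper} gives
\[
G(0,(2n,x))\le\max_{|y|\le n^k}\big[G(0,(n,y))+V_n(y)+\Gamma((n,y),(2n,x))\big]+C\log n,
\]
again with $k$ absolute, and $V_n\le n^{3/4}$ on this ball. After dropping $V_n$, semiconvexity lets us restrict $y$ to $\Z^d$ at a bounded cost.

By Lemma~\ref{lem:conc} with $p>12kd$ and a union bound, all the remaining kernels are within $n^{3/4}$ of their means with probability tending to $1$. Since $\Gamma\le G+C_1$, we obtain $\mu_{2n}\le2\mu_n+Cn^{3/4}$. Hence $\lambda(b)=\lim\mu_n/n$ is finite, and
\[
\lambda(b)n-Cn^{3/4}\le\mu_n\le\lambda(b)n.
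\]
The same argument with the cut at time $0$, together with Lemma~\ref{lem:lower}, gives $\mu_n\le\E S_{0,n}f_b(0)\le\mu_n+Cn^{3/4}$. With Lemma~\ref{lem:conc}, this proves \eqref{eq:rateupper} and $\E g\le0$. It also makes $\lambda$ a locally uniform limit of the continuous functions $(\nu,b)\mapsto n^{-1}\E S_{0,n}f_b(0)$.

Translating each $V_j$ by $\pm jy/n$ preserves the law of the forcing. Adding $\mp y/n$ to the controls and using $D^2L\le\kappa$, we get
\begin{equation}\label{eq:shear}
\E G(0,(n,x+y))+\E G(0,(n,x-y))\ge2\E G(0,(n,x))-\kappa|y|^2/n.
\end{equation}
The choice $y=nb'/\kappa$ yields $\lambda(b+b')+\lambda(b-b')\ge2\lambda(b)+|b'|^2/\kappa$, so $\lambda$ is strictly convex.

Finally, let $z=(n,x)$. Let $\xi$ be the center of the largest bump of time $n$ in $B(x,\sqrt n)$, or $x$ if there is none. Then $\E\hat V_n(\xi)\ge cn^{d/(2\alpha)}-C$ by \eqref{eq:tail} and \eqref{eq:Vhat}. Going through $(n,\xi)$ and $(n+1,\xi)$, and using independence and \eqref{eq:shear}, we find
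\[
0\ge\E g(0,(2n+1,2x))\ge2\E g(0,z)+cn^{d/(2\alpha)}-C.
\]
Also $-\E g(0,z)\ge|x|-Cn$, by the bound $\E g\le0$ for the slope $b-x/|x|$. These two estimates imply \eqref{eq:ratelower}.
\end{proof}

\begin{lem}\label{lem:shape}
If $h_0(x)=b\cdot x+o(|x|)$ is deterministic and continuous, then $n^{-1}h(\lfloor nt\rfloor,nx)\to\lambda(b)t+b\cdot x$ in probability, locally uniformly on $(0,\infty)\times\R^d$. If $h$ is a stationary solution with slope $b$, then $\E[h(z)-h(w)]=(\lambda(b),b)\cdot(z-w)$.
\end{lem}

\begin{proof}
By \eqref{eq:cone}, it suffices to prove the first claim at a fixed $(t,x)$. The upper bound follows from $h_0\le C_\eps+\max_{i,\pm}f_{b\pm\eps\mathbf e_i}$, \eqref{eq:softmax}, and \eqref{eq:rateupper}. For the lower bound, apply Lemma~\ref{lem:lower} from time $1$ along a displacement that nearly attains the infimum in \eqref{eq:rateupper}. This displacement is $O(n)$ because $-\E g(0,(m,y))\ge|y|-Cm$, and we have $h_1(y)\ge b\cdot y-o(|y|)$.

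If $h$ is stationary, conditioning on $h_0$ shows that $h(n,nv)/n\to\lambda(b)+b\cdot v$ in probability. The increments of $h(n,nv)$ are stationary, and are bounded below by \eqref{eq:cone}. By the ergodic theorem they are integrable with mean $\lambda(b)+b\cdot v$.
\end{proof}

\section{The upper tail of the kernel}\label{sec:tail}

Fix $\nu$ and $b$, and define the subadditive function
\[
N(z)=\E\,g(0,z)^-.
\]
By \eqref{eq:ratelower}, $N(z)\ge c|z|^c-C$ and $\E g(0,z)^+\le N(z)$. The purpose of this section is the following estimate.

\begin{prop}\label{prop:tail}
For every $K\ge1$, there are a $\delta>0$ and points $z_k=(n_k,x_k)$, with $n_k\to\infty$ and $|x_k|\le n_k^C$, such that
\[
\P\big(g(0,z_k)\ge KN(z_k)\big)\ge\delta.
\]
\end{prop}

\subsection{Convexity}

Ehrhard's inequality \cite{Ehr} states that $\phi^{-1}\circ\gamma$ is concave under Minkowski combinations of convex sets, where $\gamma$ is a standard Gaussian measure and $\phi$ is the standard normal distribution function. Applied to sublevel sets, it shows that a convex function of a Gaussian vector has the law of $\varphi(\zeta)$, with $\zeta$ standard normal and $\varphi$ convex and nondecreasing. Such laws form a weakly closed class, as one sees from their quantile functions.

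\begin{lem}\label{lem:ehrhard}
The law of $g(0,z)$ belongs to this class.
\end{lem}

\begin{proof}
Keep only the bumps in a large cube, and divide the cube into cells of volume $\eps$. Replace the bumps of each time in each cell by a single central bump, whose amplitude exceeds $a\ge0$ with probability $\eps\Lambda(a)$. Since $-\log\Lambda$ is concave, this amplitude is a convex nondecreasing function of an exponential variable. An exponential variable is in turn the convex function $-\log(1-\phi(\zeta))$ of a Gaussian.

The kernel is convex and nondecreasing in the amplitudes, so the discretized kernel is a convex function of a Gaussian vector. It converges in law to the original as $\eps\to0$ and then the cube grows.
\end{proof}

Suppose for the rest of the section that Proposition~\ref{prop:tail} fails for some $K$. By \eqref{eq:crude} and \eqref{eq:Xi}, $\P(g(0,(n,x))\ge0)\to0$ if $|x|\ge n^C$ and $|x|\to\infty$. So $\P(g(0,z)\ge KN(z))\to0$ whenever $|z|\to\infty$.

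Represent $g(0,z)/N(z)$ as $\varphi_z(\zeta)$. Since $\E\varphi_z(\zeta)^-=1$, we have $\varphi_z(0)\ge-2$. Also $\varphi_z(t_z)\le K$ for some $t_z\to\infty$. Convexity and monotonicity give
\[
|\varphi_z(t)-\varphi_z(0)|\le(K+2)|t|/t_z\qquad\text{for all }t\le t_z.
\]
Hence $\varphi_z(0)\to-1$, and $g(0,z)/N(z)\to-1$ in probability. Using Markov's inequality for bounded $z$, we conclude that
\begin{equation}\label{eq:det}
\lim_{s\to\infty}\sup_z\P\big(g(0,z)>s-\tfrac12N(z)\big)=0.
\end{equation}
We will show that this is impossible.

\subsection{Charts}

We do not know the shape of the sublevel sets of $N$, so we measure them by the convex bodies they contain. For real $t\ge1$, put $\bar N(t,x)=N(\lfloor t\rfloor,x)+N(1,0)$, and put $\bar N=\infty$ for $t<1$. This function is subadditive on $\R^{d+1}$.

A \emph{chart of cost $s$} is a symmetric convex body $E\subset\R^{d+1}$ such that $E\supset B(0,s^{3/4})$ and $\bar N\le s$ on some translate $z_E+E$. For each integer $l\ge1$, the body $lE$ is then a chart of cost $ls$, with center $lz_E$. By \eqref{eq:cone}, $\bar N(t,x)\le C(t+|x|^2/t)$ for $t\ge1$, so $B(0,cs)$ is a chart of cost $s$ when $s$ is large.

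The next lemma passes from one pair of points to many by stepping back in time, a device from \cite{BSS}.

\begin{lem}\label{lem:sup}
Fix $m$. Let $E$ be a chart of cost $s$ and let $z$ be any point. With probability tending to $1$ as $s\to\infty$, uniformly in $E$ and $z$, all time-ordered $w,w'\in(mE\cup\{z\})\cap(\Z\times\R^d)$ satisfy
\begin{equation}\label{eq:sup}
g(w,w')\le6s-\tfrac12\bar N(w'-w+3z_E).
\end{equation}
\end{lem}

\begin{proof}
Cover the set by boundedly many translates of $E/8$, and fix two of them, $Q$ and $Q'$. Choose $u,u'\in\Z\times\R^d$ so that $Q-u$ and $u'-Q'$ lie in $z_E+E/4$. For $w\in Q$ and $w'\in Q'$, subadditivity gives $\bar N(w'-w+3z_E)\le N(u'-u)+2s$. So a violation of \eqref{eq:sup} implies $g(w,w')>5s-\frac12N(u'-u)$. Let $p$ be the probability that this holds for some such pair.

Choose such a $w'$ at the earliest possible time, measurably with respect to the earlier kicks. By independence and Markov's inequality, $g(w',u')\ge-2s$ with conditional probability at least $1/2$. So with probability at least $p/2$, some $w\in Q$ has $g(w,u')>3s-\frac12N(u'-u)$. Choose such a $w$ at the latest possible time and argue in the same way backward. We get
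\[
p/4\le\P\big(g(u,u')>s-\tfrac12N(u'-u)\big),
\]
which tends to $0$ by \eqref{eq:det}.
\end{proof}

We now show that a point of small cost far outside a chart yields a much larger chart. The cutting argument follows Burago \cite{Bur}, whose lemma was applied to Hamilton--Jacobi equations in \cite{TY}. We use the theorem of Stromquist and Woodall \cite{SW}: given $k$ finite nonatomic measures on an interval and $\theta\in[0,1]$, some union of at most $k$ subintervals carries the fraction $\theta$ of each.

\begin{lem}\label{lem:grow}
There is an integer $A=A(d)\ge2$ so that the following holds for any integers $r,l\ge1$ and all sufficiently large $s$. If $E$ is a chart of cost $s$, and $N(z)\le ls$ for some $z\notin2rlE$, then there is a chart of cost $As$ and volume at least $r|E|$.
\end{lem}

\begin{proof}
Write $z=(n,x)$, and note that $|z|\le s^C$. Fix a realization for which $g(0,z)\ge-2ls$, the kicks are $s^C$-tame, and \eqref{eq:sup} holds with $m=2rl+1$. We use the convention $g(w,w)=0$.

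We construct a path $0=w_0,w_1,\dots,w_n=z$, with $w_j$ at time $j$, by repeated bisection. Between two chosen points $w,w'$, use \eqref{eq:upper} and \eqref{eq:Vhat} to insert $w''$ at the middle time with
\[
g(w,w'')+g(w'',w')\ge g(w,w')-C\log s.
\]
Inductively, each new point has $g(0,w'')+g(w'',z)\ge g(0,z)-s$. By \eqref{eq:crude} all points thus stay in a ball whose radius is a fixed power of $s$, so the constant does not deteriorate. Each time is reached after $O(\log s)$ bisections. By superadditivity, if we cut the path at any $l+2$ or fewer times, then
\begin{equation}\label{eq:additive}
g(0,z)-s\le\sum_{\text{pieces }[w,w']}g(w,w')\le g(0,z).
\end{equation}

Next, $w_{j+1}-w_j\in E$ whenever $w_j\in2rlE$. If not, the spatial step is longer than $s^{2/3}$. Move $w_j$ by $s^{2/3}$ in the direction of that step, to a point $w$. This lowers the $L$-cost of the step by at least $cs^{4/3}$. It loses at most $Cs$ from $\hat V_j$, by \eqref{eq:Vhat} and by \eqref{eq:sup} for the pair $w_j,w_j+(1,0)$. Since $g(0,w_j)\le6s$, \eqref{eq:additive} gives $g(w,z)\ge cs^{4/3}-Cls$, contrary to \eqref{eq:sup}.

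Cut the path each time its displacement since the previous cut leaves $rE$. Each such displacement lies in $(r+1)E$. Since $z\notin2rlE$, we obtain $l$ complete pieces, all inside $2rlE$. The rest of the path has $g\le6s$, so by \eqref{eq:additive} one of the $l$ pieces has $g\ge-9s$. Let $\xi\notin rE$ be its displacement.

If $w,w'$ are ordered points of this piece, then two more cuts give $g(w,w')\ge-9s-s-12s$. Hence, by \eqref{eq:sup} or trivially if $w=w'$,
\begin{equation}\label{eq:cheap}
\bar N(w'-w+3z_E)\le56s.
\end{equation}
Interpolate the piece linearly, and apply \cite{SW} to the $k=2d+2$ positive and negative variations of its coordinates. For each $\theta\in[0,1]$, this writes $\theta\xi$ as a sum of $k$ increments $w'-w$ as in \eqref{eq:cheap}, plus an element of $2kE$. By subadditivity,
\[
\bar N\le116ks\qquad\text{on}\quad63kz_E+[0,1]\xi+58kE.
\]
So $E'=58kE+[-\frac12,\frac12]\xi$ is a chart of cost $As$, with $A=116k$. The chords of $E$ parallel to $\xi$ have length at most $2|\xi|/r$. Projecting along $\xi$ gives $|E'|\ge\frac r2(58k)^d|E|\ge r|E|$.
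\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tail}]
Let $v(s)$ be the supremum of the volumes of the charts of cost $s$. Let $T(s)$ be the supremum of the time coordinate on $\{\bar N\le s\}$. For large $s$, \eqref{eq:ratelower} and \eqref{eq:rateupper} give
\begin{equation}\label{eq:vT}
1\le v(s)\le s^{C_2},\qquad T(s)\ge cs^{4/3}.
\end{equation}
Fix an integer $p>\max\{C_2,2d+2\}$, put $r=2A^p$, and let $k$ be a large integer. Call $s$ \emph{steady} if $v(As)<A^pv(s)$. By \eqref{eq:vT} there are arbitrarily large steady values.

Let $s$ be large and steady, and take a chart $E$ of cost $s$ with $|E|\ge v(s)/2$. Lemma~\ref{lem:grow} shows that $\{\bar N\le ls\}\subset3rlE$ for all integers $l\le A^{2k}$. Therefore
\[
v(ls)\le(3rl)^{d+1}v(s),\qquad T(ls)\le3rl\,T(s).
\]
If none of the values $A^is$ with $k\le i<2k$ were steady, we would have $v(A^{2k}s)\ge A^{pk}v(s)$. For large $k$ this contradicts the first inequality. So $ls$ is steady for some $l\in[A^k,A^{2k}]$, and for large $k$ the second inequality gives $T(ls)\le l^{5/4}T(s)$.

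Iterating, we get $T(s)=O(s^{5/4})$ along a sequence tending to infinity. This contradicts \eqref{eq:vT}.
\end{proof}

\section{Merging of solutions}\label{sec:merge}

In this section $n\to\infty$ and the terminal point is the origin. We consider two solutions $h^1,h^2$ started at time $-2n+1$ from deterministic, semiconvex, $n^k$-tame data, with $k$ fixed. All estimates are uniform in the data. We write $U^i_j$ and $s^i_j$ for the associated functions.

A solution \emph{uses} a bump of time $j$ if its slack $s_j$ is at most $\log^2n$ somewhere on the support of the bump.

\begin{lem}\label{lem:delete}
If the kicks are $n^k$-tame and $n$ is large, then $h^i$ uses finitely many bumps. Deleting any set of bumps that it does not use lowers $h^i(0,0)$ by at most $1$.
\end{lem}

\begin{proof}
Finiteness follows from \eqref{eq:slack}. Delete the bumps one kick at a time. As long as the total loss is at most $1$, monotonicity shows that no slack has decreased by more than $1$. So by Lemma~\ref{lem:upper} each step loses at most $n^{-2}$.
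\end{proof}

\begin{prop}\label{prop:merge}
Fix $r<\infty$. Outside an event of probability $o(1)$, the following holds. If $h^1$ and $h^2$ use a common bump at a time before $-n$, and
\begin{equation}\label{eq:endreg}
h^1_{-1}\ge h^1(0,0)-\log^2n\quad\text{on }B(0,r),
\end{equation}
then $\osc(h^1_{-1}-h^2_{-1};B(0,r))=o(1)$.
\end{prop}

The idea is to find one very large bump through whose tip both solutions must pass. Put
\[
a_0=n^{1/(4\alpha)},\qquad\eta=1/\log n.
\]
A bump $(j,x,a)$ with $-2n<j\le-2$ and $a\ge a_0$ is \emph{$\theta$-shared} if, for each $i$, there is a $y_i\in B(x,a^{1/4})$ with $s^i_j(y_i)\le\theta a$.

We work on an event $\Omega_n$ defined by three conditions. The first is that $M_j(y)\le n\langle y\rangle$ for $-2n<j<0$. By \eqref{eq:slack}, all used or $1$-shared bumps then have $|x|+a\le n^{k'}$ for a fixed $k'$. The other two apply to each of these kicks inside $B(0,n^{k'+1})$. Every unit ball must contain at most $\log n$ centers. For every dyadic $a\in[1,n^{k'}]$, every ball of radius $\sqrt a$ must contain at most $\log n$ centers of amplitude at least $a^{1/3}$. We may assume $\alpha\ge3d/2$, and then $\P(\Omega_n)\to1$ by \eqref{eq:Xi} and Poisson tail bounds.

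\subsection{Finding a shared bump}

\begin{lem}\label{lem:shared}
Outside an event of probability $o(1)$, if $h^1$ and $h^2$ use a common bump before time $-n$, then there is a $2\eta$-shared bump.
\end{lem}

\begin{proof}
Call a bump \emph{heavy} if its time is in $[-n,-2]$ and its amplitude is at least $a_0^2$. We claim that, with high probability, each solution $\Gamma(w,\cdot)$ uses a heavy bump, where $w=(j,y)$ ranges over $-2n<j<-n$ and $y\in\Z^d\cap B(0,n^{k'+1})$.

Fix $w$ and delete all heavy bumps. For each $l\in[-n,-2]$, choose a minimizer $y_l$ of the resulting slack. These points are independent of the heavy bumps. Except with probability $\exp(-cna_0^{-2\alpha})=\e^{-c\sqrt n}$, some heavy bump $(l,x,a)$ has $\rho(y_l-x)\ge1/2$. On $\Omega_n$, restoring it raises the terminal value by at least $a_0^2/2-C\log n>1$, by \eqref{eq:slack}. Lemma~\ref{lem:delete} and a union bound prove the claim.

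Now take $y_1,y_2$ in the support of the common bump, of time $j$, with $s^i_j(y_i)\le\log^2n$. If a bump of amplitude at least $a_0$ covers $y_1$ or $y_2$, then it is $2\eta$-shared. Otherwise $V_j(y_i)\le a_0\log n$ for both $i$. By \eqref{eq:sqrt}, a nearby $y\in\Z^d$ then has $U^i_j(y)\le Ca_0\log n$ for both $i$.

By Lemma~\ref{lem:lower}, at all later times the slack of $h^i$ exceeds that of $\Gamma((j,y),\cdot)$ by at most $U_j^i(y)$. So a heavy bump used by the latter solution is $2\eta$-shared.
\end{proof}

\subsection{The largest shared bump}

We call a bump $\bump=(j,x,a)$ a \emph{funnel} if
\begin{enumerate}
\item[(F1)] no other bump of time $j$ and amplitude at least $a^{1/3}$ is centered in $B(x,2a^{1/4})$;
\item[(F2)] $\osc(\nabla U^i_j;B(x,2))\le a^{2/5}$ for $i=1,2$;
\item[(F3)] deleting $\bump$ lowers each $h^i(0,0)$ by at least $\eta a$.
\end{enumerate}
The next proof is a local modification argument, of the general kind used in \cite{vdBK}. The power tail makes the modifications inexpensive.

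\begin{lem}\label{lem:funnel}
Outside an event of probability $o(1)$, the $2\eta$-shared bump of largest amplitude, if there is one, is a funnel.
\end{lem}

\begin{proof}
Let $\mathcal M(\omega)$ be the set of $\bump$ such that $\omega+\bump\in\Omega_n$ and $\bump$ is the largest $2\eta$-shared bump of $\omega+\bump$. Let $\mathcal T(\omega)$ be the set of $\bump$ that are the strictly largest $\eta$-shared bump of $\omega+\bump$. Write $\mu$ for the intensity measure. The Mecke formula gives $\E\mu(\mathcal T)\le1$. It also reduces the lemma to showing that the elements of $\mathcal M$ that are not funnels in $\omega+\bump$ have measure $o(1)\mu(\mathcal T)$, uniformly in $\omega$.

\emph{Step 1: replacement.} Let $\bump=(j,x,a)\in\mathcal M$. Let $\bump'=(j,x',a')$, with $|x'-x|\le\sqrt a$ and $a<a'\le a\log^4n$. Unprimed quantities refer to $\omega+\bump$ and primed ones to $\omega+\bump'$. Put
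\[
W=V_j'-V_j,\qquad\Theta=\max_is^i_j(x')+\sup W-W(x').
\]
We claim that $\bump'\in\mathcal T$ if $\Theta\le\eta a'/2$.

For either solution, the replacement raises $h(0,0)$, and each $h_l(y)+V_l(y)+\Gamma((l,y),0)$, by at most $\sup W$. Also
\[
s'_j(x')=s_j(x')+h'(0,0)-h(0,0)-W(x').
\]
Thus $s_j'(x')\le\Theta$, and $\bump'$ is $\eta$-shared. Since $s_j'(x')\ge-C\log n$, the same identity gives $h'(0,0)-h(0,0)\ge\sup W-\Theta-C\log n$. Hence $s_l\le s_l'+\Theta+C\log n\le s_l'+\eta a'$ everywhere. Any other $\eta$-shared bump of $\omega+\bump'$ with amplitude at least $a'$ would therefore be $2\eta$-shared in $\omega+\bump$. This contradicts the maximality of $\bump$ and proves the claim.

\emph{Step 2: conditions (F1) and (F2).} Let $y_1,y_2$ witness that $\bump$ is $2\eta$-shared. A bump of amplitude at least $100a$ covering either point would also be $2\eta$-shared. So $V_j(y_i)\le Ca\log n$, and \eqref{eq:sqrt} gives
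\begin{equation}\label{eq:Uball}
U_j^i+|\nabla U^i_j|^2\le Ca\log n\quad\text{on }B(x,3\sqrt a).
\end{equation}
Thus $\Theta\le Ca\log n$, and Step 1 applies whenever $a'\ge a\log^3n$.

Partition the space of bumps into cells $\{j\}\times Q\times[\bar a,2\bar a)$, with $\bar a$ dyadic and $Q$ a cube of diameter $\sqrt{\bar a}$. If a cell meets $\mathcal M$, then
\[
\{j\}\times Q\times[2\bar a\log^3n,\,4\bar a\log^3n)\subset\mathcal T.
\]
These sets are disjoint. By \eqref{eq:tail}, each has at least $c\log^{-3\alpha}n$ times the measure of its cell.

In such a cell, (F1) fails on a fraction at most $C\bar a^{-d/4}\log n$ of $Q$, by the definition of $\Omega_n$. For (F2), note that $\nabla U^i_j$ does not depend on the $j$th kick. Semiconcavity, the divergence theorem, and \eqref{eq:Uball} bound the mass of $|D^2U_j^i|$ on the doubled cube by $C|Q|\sqrt{\log n}$. The Poincar\'e inequality and the interior Lipschitz bound for concave functions give
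\[
\osc(\nabla U^i_j;B(y,2))\le C+C|D^2U^i_j|(B(y,3)).
\]
So (F2) fails on a fraction at most $C\bar a^{-2/5}\sqrt{\log n}$ of $Q$. Since $\bar a\ge a_0/2$, the elements of $\mathcal M$ violating (F1) or (F2) have measure at most $n^{-c}\mu(\mathcal T)$.

\emph{Step 3: condition (F3).} Suppose $\bump\in\mathcal M$ satisfies (F1). Then $V_j(y_i)\le a+\sqrt a$, so \eqref{eq:sqrt} gives
\begin{equation}\label{eq:tip}
U_j^i(x)\le(1+3\eta)a,\qquad s^i_j(x)\le3\eta a.
\end{equation}
Step 1 therefore applies with $x'=x$ and $a'\in[6a,9a]$.

Let $\sigma_i$ be the slack of $h^i$ at $(j,x)$ in the configuration $\omega$, and put $\sigma=\max_i\sigma_i$. This number does not depend on $a$. We have $s^i_j(x)=\sigma_i-a+\gamma_i$, where $\gamma_i\ge0$ is the gain in $h^i(0,0)$ from adding $\bump$. Hence $\sigma\le(1+3\eta)a$. If (F3) fails, then also $\sigma\ge(1-2\eta)a$, by \eqref{eq:slack}.

So for fixed $(j,x)$, the offending amplitudes satisfy $|a-\sigma|\le3\eta\sigma$. If there are any, then $\{(j,x)\}\times[7\sigma,8\sigma]\subset\mathcal T$. By \eqref{eq:tail}, the offending bumps have total measure at most $C\eta\,\mu(\mathcal T)$.
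\end{proof}

\subsection{Passing through a funnel}

\begin{proof}[Proof of Proposition~\ref{prop:merge}]
By Lemmas~\ref{lem:shared} and~\ref{lem:funnel}, we may assume that $\Omega_n$ holds and that there is a $2\eta$-shared funnel $(j,x,a)$. At time $j$ we measure positions $y$ from $x$, and we drop the subscript $j$ from $U^i$ and $s^i$.

On the unit ball, $V_j-a\rho$ is $a^{2/5}$-Lipschitz by (F1), and $U^i$ is $C\sqrt a$-Lipschitz by \eqref{eq:tip} and \eqref{eq:sqrt}. Outside it, $s^i\ge\eta a-C\log n$ by (F3) and \eqref{eq:slack}. So the minimum of $s^i$ is attained in the ball, and \eqref{eq:slack} gives
\begin{equation}\label{eq:well}
ca|y|^2-C\log n\le s^i(y)\le Ca|y|^2+C\log n,\qquad|y|\le1.
\end{equation}

Fix $\xi\in B(0,r)$. Let $\Gamma(y)$ and $\Gamma_\xi(y)$ be the kernels from position $y$ at time $j$ to the origin and to $(-1,\xi)$. Then $\Gamma_\xi\le\Gamma+C$ by \eqref{eq:cone}. Put $\Psi F=S_{j+1,-1}\Phi F(\xi)$ and $F^i=h_j^i+V_j$, so that $\Psi F^i=h^i(-1,\xi)$.

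Let $y_*$ maximize $F^1+\Gamma_\xi$. By \eqref{eq:upper}, \eqref{eq:endreg}, and \eqref{eq:slack}, both $s^1(y_*)$ and $\Gamma(y_*)-\Gamma_\xi(y_*)$ are at most $3\log^2n$. Then $s^2(y_*)\le C\log^2n$ by \eqref{eq:well}. Lemma~\ref{lem:lower} now gives $\Psi F^i\ge h^i(0,0)-C\log^2n$ for both $i$. With $\eps=a^{-9/20}$, it follows that
\begin{equation}\label{eq:Floc}
F^i(y)+\Gamma_\xi(y)\le\Psi F^i-ca^{1/10},\qquad|y|>\eps.
\end{equation}

We show next that near the tip the two profiles are almost translates of one paraboloid. Let $p_i$ and $p$ be subgradients of $h^i_j$ and $\Gamma$ at $0$, so $|p_i+p|\le C\sqrt a$. Both functions are semiconvex, and their sum is a constant minus $U^i$. By (F2), each is therefore within $Ca^{2/5}|y|$ of its tangent plane on the unit ball. For all $y$, \eqref{eq:sqrt} and the semiconvexity of $h_j^1$ give
\begin{equation}\label{eq:Gglobal}
\Gamma(y)-\Gamma(0)-p\cdot y\le C\sqrt a\,|y|+\kappa|y|^2.
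\end{equation}
Define
\[
q(y)=-\tfrac12y\cdot D^2\rho(0)y,\qquad P_\tau(y)=-\Gamma(0)-p\cdot y-aq(y-\tau),\qquad\psi(\tau)=\Psi P_\tau.
\]
The form $q$ is positive definite. Completing the square, we find
\[
F^i=c_i+P_{\tau_i}+O(a^{2/5}\eps+a\eps^3)=c_i+P_{\tau_i}+o(1)\quad\text{on }B(0,\eps).
\]
Here $|\tau_i|\le Ca^{-1/2}$ and $c_i=h^i(0,0)+O(\log n)$, and neither depends on $\xi$.

By \eqref{eq:Floc} and Lemma~\ref{lem:upper}, $\Psi F^i\le c_i+\psi(\tau_i)+o(1)$. In particular $\psi(\tau_i)\ge-C\log^2n$. By \eqref{eq:Gglobal}, $P_{\tau_i}+\Gamma_\xi\le-ca^{1/10}$ outside $B(0,\eps)$. So Lemma~\ref{lem:upper} applies in the other direction as well, and
\begin{equation}\label{eq:rankone}
h^i(-1,\xi)=c_i+\psi(\tau_i)+o(1).
\end{equation}

Finally, $\Phi P_\tau=(\Phi P_0)(\cdot-\tau)-p\cdot\tau$ is semiconvex in $\tau$, and hence so is $\psi$. For $|\tau|\le1/2$, \eqref{eq:upper} gives $\psi(\tau)\le Ca^{2/5}$; here we use the tangent plane bound for $|y|\le1$ and \eqref{eq:Gglobal} for $|y|>1$. Together with the lower bound at $\tau_1$, this makes $\psi$ Lipschitz on $B(0,1/8)$ with constant $Ca^{2/5}$. Thus $|\psi(\tau_1)-\psi(\tau_2)|\le Ca^{-1/10}$. By \eqref{eq:rankone}, $h^1(-1,\xi)-h^2(-1,\xi)=c_1-c_2+o(1)$ uniformly in $\xi$.
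\end{proof}

\section{Proof of uniqueness}\label{sec:unique}

We use the BK inequality for marked Poisson processes \cite{vdB}. If $A$ and $A'$ are increasing events, then the probability that $\omega$ has two disjoint finite subsets, one in $A$ and one in $A'$, is at most $\P(A)\P(A')$. This form follows from the one in bounded regions by monotone convergence.

\begin{prop}\label{prop:unique}
Let $h$ and $\tilde h$ be stationary solutions with slope $b$ and the same forcing. Suppose that the pair $(h,\tilde h)$ is jointly stationary and jointly nonanticipating. Then $h=\tilde h$ almost surely.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:tail} with $K=200$. Let $z=(n,x)$ run along the resulting sequence, so that $N=N(z)\to\infty$. Put
\[
Z=g(-2z,0),\qquad Y=h(0)-h(-2z)-(\lambda(b),b)\cdot2z,
\]
and define $\tilde Y$ from $\tilde h$ in the same way. By Lemmas~\ref{lem:lower} and~\ref{lem:shape}, $Y\ge Z$ and $\E Y=0$. Therefore
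\begin{equation}\label{eq:Yplus}
\E Y^+=\E Y^-\le\E Z^-\le2N,
\end{equation}
and likewise for $\tilde Y$. Choose $\tau\in[170N,180N]$ with $\P(\tau\le Z<\tau+1)\le1/N$.

Call the kicks at times $-2n<j<-n$ \emph{early}. Let $\mathcal F$ be generated by $\nabla h_{-2n}$, $\nabla\tilde h_{-2n}$, the kick at time $-2n$, and the kicks at times $j\ge-n$. The early kicks are independent of $\mathcal F$. Given $\mathcal F$, the variables $Z,Y,\tilde Y$ are increasing functions of them.

Let $A_0\in\mathcal F$ be the event on which
\[
g(-z,0)\ge-10N,\qquad\P(Y\ge\tau\mid\mathcal F)\le\tfrac18,\qquad\P(\tilde Y\ge\tau\mid\mathcal F)\le\tfrac18.
\]
By Markov's inequality and \eqref{eq:Yplus}, $\P(A_0)\ge7/10$. The event
\[
\{g(-2z,-z)-\hat V_{-2n}(-2x)\ge199N\}
\]
depends only on the early kicks, and has probability at least $\delta-o(1)$. By superadditivity, $A=A_0\cap\{Z\ge\tau+1\}$ thus has probability at least $\delta/2$ for large $n$.

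With probability $1-o(1)$, the solutions $h$, $\tilde h$, and $\Gamma(-2z,\cdot)$ pose $n^C$-tame problems from time $-2n+1$, up to additive constants. Suppose that this holds, that $A$ occurs, and that $h$ and $\Gamma(-2z,\cdot)$ use no common early bump. By Lemma~\ref{lem:delete}, the early bumps used by the first solution suffice for $Y\ge\tau$, and those used by the second suffice for $Z\ge\tau$. By the BK inequality, applied conditionally on $\mathcal F$, this has probability at most
\[
\E\big[\mathbf 1_{A_0}\P(Z\ge\tau\mid\mathcal F)\,\P(Y\ge\tau\mid\mathcal F)\big]\le\tfrac18\P(A)+1/N.
\]
The same holds for $\tilde h$. So with probability at least $\frac34\P(A)-o(1)$, each of $h$ and $\tilde h$ uses an early bump in common with $\Gamma(-2z,\cdot)$.

By stationarity, $h$ and $\tilde h$ satisfy \eqref{eq:endreg} with probability $1-o(1)$. Condition on the data at time $-2n+1$, and apply Proposition~\ref{prop:merge} to both pairs, with $h^2=\Gamma(-2z,\cdot)$. We obtain
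\[
\P\big(\osc(h_{-1}-\tilde h_{-1};B(0,r))\le\eps\big)\ge\delta/4\qquad\text{for all }r,\eps>0.
\]
Hence $D_j=\{h_j-\tilde h_j\text{ is constant}\}$ has probability at least $\delta/4$. Note that $\delta$ does not depend on the pair.

The events $D_j$ increase with $j$ and have equal probabilities, so they agree almost surely. Thus $D_0$ is invariant under all translations. It is independent of the kicks from time $j$ onward for every $j$, and so it is independent of $\omega$. If $\P(D_0)<1$, conditioning on its complement gives another pair satisfying our hypotheses, for which $\P(D_0)=0$. This is impossible, so $\P(D_0)=1$. The equation and the normalization now give $h=\tilde h$.
\end{proof}

\section{Tightness and proof of the main theorem}\label{sec:tight}

The remaining assertions come from compactness. Constructing stationary solutions as limits of averaged laws is standard; see \cite{DH,CS,DGR,Dun}. As in \cite{CS}, convexity of the growth rate identifies the slope of the limit.

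\begin{lem}\label{lem:tight}
Let $(h^k,\omega^k)$ be one of the following sequences:
\begin{enumerate}
\item[(i)] stationary solutions with parameters $(\nu_k,b_k)\to(\nu,b)$, together with their forcing;
\item[(ii)] the solution in Theorem~\ref{thm:main}(2) and its forcing, translated so that $(t_k,x_k)$ becomes the origin, and normalized by $h^k(0)=0$.
\end{enumerate}
Then the sequence is tight, and every limit point is a stationary solution with viscosity $\nu$ and slope $b$.
\end{lem}

\begin{proof}
Fix $z$ and $v$, and put $I_k=h^k(z+(1,v))-h^k(z)$. By \eqref{eq:cone}, the $I_k$ are bounded below by a constant. We claim that
\begin{equation}\label{eq:incr}
\limsup_{k\to\infty}\E\min\{I_k,m\}\le\lambda(b)+b\cdot v\qquad\text{for all }m<\infty.
\end{equation}
In case (i) this follows from Lemma~\ref{lem:shape} and the continuity of $\lambda$. In case (ii), the average of $I_k$ over $(t_k,x_k)$ telescopes along lines of direction $(1,v)$. By Lemma~\ref{lem:shape} it converges in probability to $\lambda(b)+b\cdot v$. Jensen's inequality and bounded convergence then give \eqref{eq:incr}.

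It follows that $h^k(z)$ is tight for each $z$. Since the slices are semiconvex, the $h^k$ are tight for locally uniform convergence. Semiconvexity also bounds $h^k_j$ below by a tight multiple of $-\langle y\rangle^2$. For every $l\ge1$, \eqref{eq:cone} gives
\[
h^k_j(y)\le h^k(j+l,0)+C_1l+\kappa|y|^2/l.
\]
These growth bounds let us pass to the limit in the equation, using a Skorokhod representation that includes the variables $\sup_yV_j(y)/\langle y\rangle$. Any limit $h$ is thus a solution. It is nonanticipating, and the law of $(\nabla h,\omega)$ is translation invariant.

It remains to find the slope. By \eqref{eq:incr}, the increments of $h$ are integrable and $\E h(1,v)\le\lambda(b)+b\cdot v$. For $z\in\Z^{d+1}$, the ergodic theorem shows that $h(nz)/n$ converges almost surely and in $L^1$. The limit is invariant under all translations, because $h(w+nz)-h(nz)$ is bounded in $L^1$. It is therefore the conditional expectation of $h(z)$ given the invariant $\sigma$-algebra, and so is additive in $z$. Together with \eqref{eq:cone}, this shows that
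\[
h(t,x)=\lambda't+b'\cdot x+o(|t|+|x|)\quad\text{almost surely}
\]
for some integrable random $(\lambda',b')$. Conditioning on $h_0$ in Lemma~\ref{lem:shape} gives $\lambda'=\lambda(b')$. Hence
\[
\E\lambda(b')+\E b'\cdot v\le\lambda(b)+b\cdot v\qquad\text{for all }v\in\Z^d.
\]
This forces $\E b'=b$ and $\E\lambda(b')\le\lambda(b)$. Since $\lambda$ is strictly convex, $b'=b$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Case (ii) of Lemma~\ref{lem:tight} provides a stationary solution with slope $b$. Given two such solutions, couple them so that they are conditionally independent given $\omega$. The pair is jointly stationary. It is jointly nonanticipating, because the conditional law of $(h_j)_{j\le0}$ given $\omega$ depends only on the bumps at negative times. By Proposition~\ref{prop:unique} the two solutions agree. So their conditional laws given $\omega$ are the same point mass, at a function $h^{\nu,b}(\omega)$. This proves (1).

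In both cases of Lemma~\ref{lem:tight}, it now follows that $(h^k,\omega^k)$ converges in law to $(h^{\nu,b}(\omega),\omega)$. Each $\omega^k$ has the law of $\omega$. Approximating $h^{\nu,b}$ in probability by continuous functions of $\omega$, we conclude that $h^k-h^{\nu,b}(\omega^k)\to0$ locally uniformly in probability. Case (ii) is assertion (2), and case (i) is assertion (3).
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ale} K.~S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25, 1997.
\bibitem{Bak} Y.~Bakhtin. Inviscid Burgers equation with random kick forcing in noncompact setting. \emph{Electron. J. Probab.} 21, 2016.
\bibitem{BCK} Y.~Bakhtin, E.~Cator, and K.~Khanin. Space-time stationary solutions for the Burgers equation. \emph{J. Amer. Math. Soc.} 27, 2014.
\bibitem{BD} Y.~Bakhtin and D.~Dow. Differentiability of the effective Lagrangian for Hamilton--Jacobi--Bellman equations in dynamic random environments. arXiv:2305.17276.
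\bibitem{BK} Y.~Bakhtin and K.~Khanin. On global solutions of the random Hamilton--Jacobi equations and the KPZ problem. \emph{Nonlinearity} 31, 2018. arXiv:1708.02134.
\bibitem{BL} Y.~Bakhtin and L.~Li. Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation. \emph{Comm. Pure Appl. Math.} 72, 2019.
\bibitem{BSS} R.~Basu, V.~Sidoravicius, and A.~Sly. Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.
\bibitem{vdB} J.~van den Berg. A note on disjoint-occurrence inequalities for marked Poisson point processes. \emph{J. Appl. Probab.} 33, 1996.
\bibitem{vdBK} J.~van den Berg and H.~Kesten. Inequalities for the time constant in first-passage percolation. \emph{Ann. Appl. Probab.} 3, 1993.
\bibitem{Bur} D.~Burago. Periodic metrics. \emph{Adv. Soviet Math.} 9, 1992.
\bibitem{CS} P.~Cardaliaguet and P.~E. Souganidis. On the existence of correctors for the stochastic homogenization of viscous Hamilton--Jacobi equations. arXiv:1704.07602.
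\bibitem{CD} L.-P. Chaintron and S.~Daudin. Optimal rate of convergence in the vanishing viscosity for uniformly convex Hamilton--Jacobi equations. Preprint, 2025.
\bibitem{DLL} F.~Da Lio and O.~Ley. Uniqueness results for second-order Bellman--Isaacs equations under quadratic growth assumptions and applications. \emph{SIAM J. Control Optim.} 45, 2006.
\bibitem{DH} M.~Damron and J.~Hanson. Busemann functions and infinite geodesics in two-dimensional first-passage percolation. \emph{Comm. Math. Phys.} 325, 2014.
\bibitem{DDGLR} T.~D. Drivas, A.~Dunlap, C.~Graham, J.~La, and L.~Ryzhik. Invariant measures for stochastic conservation laws on the line. arXiv:2201.12641.
\bibitem{Dun} A.~Dunlap. Existence of stationary stochastic Burgers evolutions on $\R^2$ and $\R^3$. arXiv:1910.12305.
\bibitem{DGR} A.~Dunlap, C.~Graham, and L.~Ryzhik. Stationary solutions to the stochastic Burgers equation on the line. arXiv:1910.07464.
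\bibitem{EKMS} W.~E, K.~Khanin, A.~Mazel, and Ya.~Sinai. Invariant measures for Burgers equation with stochastic forcing. \emph{Ann. of Math.} 151, 2000.
\bibitem{Ehr} A.~Ehrhard. Sym\'etrisation dans l'espace de Gauss. \emph{Math. Scand.} 53, 1983.
\bibitem{FS} W.~H. Fleming and H.~M. Soner. \emph{Controlled Markov Processes and Viscosity Solutions}. Second edition, Springer, 2006.
\bibitem{GIKP} D.~Gomes, R.~Iturriaga, K.~Khanin, and P.~Padilla. Viscosity limit of stationary distributions for the random forced Burgers equation. \emph{Mosc. Math. J.} 5, 2005.
\bibitem{HKN} T.~Hurth, K.~Khanin, and B.~Navarro Lameda. On global solutions to the semidiscrete stochastic heat equation. arXiv:2605.23222.
\bibitem{IK} R.~Iturriaga and K.~Khanin. Burgers turbulence and random Lagrangian systems. \emph{Comm. Math. Phys.} 232, 2003.
\bibitem{JST} W.~Jing, P.~E. Souganidis, and H.~V. Tran. Stochastic homogenization of viscous superquadratic Hamilton--Jacobi equations in dynamic random environment. arXiv:1606.06409.
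\bibitem{Kif} Yu.~Kifer. The Burgers equation with a random force and a general model for directed polymers in random environments. \emph{Probab. Theory Related Fields} 108, 1997.
\bibitem{Li} L.~Li. Global solutions for continuous-time Burgers equations and infinite-volume polymer measures. arXiv:2611.08355.
\bibitem{SW} W.~Stromquist and D.~R. Woodall. Sets on which several measures agree. \emph{J. Math. Anal. Appl.} 108, 1985.
\bibitem{TY} H.~V. Tran and Y.~Yu. Optimal convergence rate for periodic homogenization of convex Hamilton--Jacobi equations. Preprint, 2021.
\end{thebibliography}

\end{document}
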